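# Irreducible symplectic 6-folds numerically equivalent to OG6

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an irreducible symplectic 6-fold whose integral second cohomology, with its sextic intersection form, is isomorphic to that of O'Grady's 6-fold is a deformation of O'Grady's 6-fold. Such a manifold deforms to a Lagrangian fibration whose period map solves a first-order differential system derived from the heat equation. This system has room for only one four-dimensional family of fibrations.

## 1. Introduction

Three deformation classes of irreducible symplectic manifolds are known in dimension 6: those of $(K3)^{[3]}$, of the generalized Kummer 6-fold, and of the sporadic manifold OG6 of [OG1]. Following [OG2], we call two irreducible symplectic manifolds of dimension $2n$ *numerically equivalent* if some isomorphism of their groups $H^2(\,\cdot\,;\mathbb Z)$ preserves the form $x\mapsto\int x^{2n}$. The problem raised in [OG2] is whether this form determines the deformation class. We solve it for OG6.

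**Theorem 1.1.** *An irreducible symplectic 6-fold which is numerically equivalent to OG6 is deformation equivalent to OG6.*

Only a part of the intersection form is needed.

**Theorem 1.2.** *An irreducible symplectic 6-fold $M$ is deformation equivalent to OG6 if and only if there are $l_1,\dots,l_6\in H^2(M;\mathbb Z)$ such that*
$$\int_M\Big(\sum_i x_il_i\Big)^6=480\Big(\sum_{i<j}x_ix_j\Big)^3\qquad\text{for all }x\in\mathbb Z^6. \tag{1.1}$$

It follows that an irreducible symplectic manifold homotopy equivalent to OG6 is a deformation of it. Indeed, the signature $(3,5)$ of the Beauville form prevents a homotopy equivalence from reversing the orientation.

For $(K3)^{[2]}$, O'Grady [OG2] reduced the problem to two kinds of projective models. Debarre, Huybrechts, Macrì and Voisin [DHMV] solved it by studying a pair of isotropic classes, and we take that starting point from them. Recently Fu, Wang and Zheng proved that $b_2=23$ characterizes the Hilbert scheme type in dimensions 4 and 6 [FWZ1, FWZ2]. In dimension 6 they recover a $K3$ surface from the fibres of a Lagrangian fibration. A similar reconstruction is not available for OG6. Its Lagrangian fibrations have four moduli, while the abelian surfaces used in [OG1] have three.

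Here is the plan of the proof. Riemann–Roch and the inequalities of [BS, FWWZ] show that $c_2(M)$ is a multiple of the dual Beauville form. We then deform $M$ so that its Picard group is spanned by two of the $l_i$, say $l$ and $m$, and the formula for $c_2$ leaves three possibilities for the nef cone. We exclude one by a cohomology computation. We exclude another, for a suitable pair, by counting involutions which act trivially on $H^2$; this is where all six classes are used.

In the remaining case $l$ defines a Lagrangian fibration with a section, and the sections of $m$ restrict to four odd theta functions on each smooth fibre. One combination of these has a cubic leading term $F$. The heat equation shows that contracting $F$ with the Donagi–Markman cubic $c$ gives a multiple of the identity. When $F$ is smooth, the pairs (fibre, $[c]$) satisfying this condition form an irreducible 7-fold, and one pair determines the fibration up to birational equivalence. The deformations of $M$ and those of OG6 both dominate this 7-fold, so they have birational members.

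The argument uses the recent proofs of the SYZ conjecture and of the conjecture on the base of a Lagrangian fibration; see Subsection 2.1.

**Notation.** We identify line bundles with their first Chern classes. We let $\operatorname{Aut}_0(X)$ be the finite group of automorphisms acting trivially on $H^2(X)$. For symmetric tensors $c\in S^3V$ and $F\in S^3V^\vee$ we define $c\cdot F\in\operatorname{End}V$ by
$$(c\cdot F)^i_r=\sum_{j,k}c^{ijk}F_{jkr}.$$
The zero cubic counts as singular.

## 2. Preliminaries

### 2.1. Results that we quote

We freely use the local Torelli theorem, surjectivity of the period map, the projectivity criterion, and deformation equivalence of birational irreducible symplectic manifolds [Hu]. Let $X$ be a projective irreducible symplectic 6-fold, with symplectic form $\sigma$.

**(A)** If $l$ is a primitive nef isotropic class, there is a Lagrangian fibration $f\colon X\to\mathbb P^3$ with connected fibres and $f^*\mathcal O(1)=l$. Semiampleness is proved in [EM, OA1], the base is identified in [OA2] (see also [Li]), and primitivity of $f^*\mathcal O(1)$ is proved in [KV] (see also [KOS]). Since $R^pf_*\mathcal O_X=\Omega^p_{\mathbb P^3}$ by [Ma], we have $h^0(l)=4$ and $H^p(l)=0$ for $p>0$.

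**(B)** If a line bundle $L$ has negative Beauville pairing with some Kähler class, then $H^p(L)=0$ for $p<3$ [Ve].

**(C)** Let $\pi\colon X\to\bar X$ be a birational morphism onto a normal projective variety. Then $\pi$ is semismall, and the stratification of $\bar X$ by iterated singular loci is its stratification by symplectic leaves [Ka].

**(D)** Consider a projective birational morphism from a smooth quasi-projective symplectic variety of dimension $2k\ge4$ onto a normal variety. If it is an isomorphism outside finitely many points of the target, every nontrivial fibre is a Lagrangian $\mathbb P^k$. See [CMS, Theorem 8.3], and the later treatments in [WW] for $k=2$ and [LL] in general.

**(E)** The groups $\operatorname{Aut}_0(X_t)$ form a local system which acts on any family of irreducible symplectic manifolds, projective or not [HT, Theorem 2.1].

**(F)** Put $r=5760\int_X\sqrt{\operatorname{td}_X}$. There is a positive multiple $t$ of the Beauville quadratic form such that $\int x^6=r\,t(x)^3$ and
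$$\int_X e^x\operatorname{td}_X=\frac r{720}(t^3+3t^2+2t)+4t+4,\qquad t=t(x).$$
Moreover
$$1440\le r\le 2880\,\frac{b_2+4}{b_2+1},$$
with equality on the right if and only if $c_2(X)\in \operatorname{Sym}^2H^2(X;\mathbb Q)$. These deformation invariant statements are in [FWWZ, Section 2]. The upper bound is due to [BS].

### 2.2. Riemann–Roch and the second Chern class

By [Ra], the Beauville lattice of OG6 is $U^{\oplus3}\oplus\langle-2\rangle^{\oplus2}$ and $\int x^6=60q(x)^3$. Let $e_i,f_i$, for $0\le i\le2$, be standard bases of the hyperbolic planes, and let $a,b$ generate the last two summands. The vectors
$$e_1-f_1,\qquad e_1+a,\qquad e_2-f_2-f_1,\qquad e_2+b-f_1$$
have square $-2$ and pairwise products $-1$. Add $e_0+f_0$ to each, and adjoin $e_0$ and $f_0$. We get six isotropic vectors with pairwise products $1$, so (1.1) holds. Hence both theorems follow from the "if" part of Theorem 1.2.

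From now on $M$ satisfies (1.1). We rescale its Beauville form to a form $q=(\,,)$ with
$$\int_Mx^6=60\,q(x)^3,\qquad q(l_i)=0,\qquad (l_i,l_j)=1\quad(i\ne j).$$
Let $q^\vee\in\operatorname{Sym}^2H^2(M;\mathbb Q)$ be the dual form.

**Proposition 2.1.** *We have $b_2(M)=8$, the form $q$ is integral and even, and*
$$\int_Me^x\operatorname{td}_M=4\binom{q(x)/2+3}{3},\qquad c_2(M)=2q^\vee. \tag{2.1}$$

*Proof.* The span of the $l_i$ has signature $(1,5)$, so $b_2\ge8$. In (F) write $q=2st$ with $s>0$. Then $r=480s^3$, and hence $3\le s^3\le8$. As a function of $k=q(x)/2$, the Riemann–Roch polynomial is
$$p(k)=\tfrac23k^3+2sk^2+\Big(\tfrac43s^2+\tfrac4s\Big)k+4.$$
The index theorem applied to $l_1+kl_2$ gives $p(\mathbb Z)\subset\mathbb Z$. Since $p(1)+p(-1)=4s+8$, we get $s\in\{3/2,\,7/4,\,2\}$. For the first two values $p(1)$ is not an integer. So $s=2$, which gives the first formula.

Equality in (F) now forces $b_2=8$ and $c_2\in\operatorname{Sym}^2H^2$. The class $c_2$ has type $(2,2)$ on all deformations, so it is a multiple of $q^\vee$. The quadratic term of $p$ gives $\int c_2x^4=288q(x)^2$. Polarizing the Fujiki relation gives $\int q^\vee x^4=4(3b_2+12)q(x)^2=144q(x)^2$. This proves the second formula.

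Finally, for $x$ integral the rational number $y=q(x)/2+2$ satisfies $\frac23(y^3-y)\in\mathbb Z$. The cube of its denominator divides $2$, so $y\in\mathbb Z$. ∎

### 2.3. Odd theta functions

Let $L$ be an ample line bundle on an abelian 3-fold $G$. We write $\Gamma=H_1(G;\mathbb Z)$, $\theta$ for the alternating form $c_1(L)$, and $K=\Gamma^\vee/\Gamma$ for the group of translations preserving $L$. The theta group acts irreducibly on $H^0(L)$ and has nondegenerate commutator pairing. It follows that
$$K\to PGL(H^0(L))\text{ is injective, and its image is its own centralizer.} \tag{2.2}$$

Suppose that $h^0(L)=4$, so that the type is $(1,1,4)$ or $(1,2,2)$. We say that $L$ is *odd* if it is symmetric and all its sections are odd.

**Lemma 2.2.** *A polarization of type $(1,1,4)$ contains no odd line bundle. A polarization of type $(1,2,2)$ contains exactly one. In particular, every line bundle of type $(1,2,2)$ has base points.*

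*Proof.* Symmetric bundles in the given class correspond to quadratic forms $Q\colon\Gamma/2\Gamma\to\mathbb F_2$ refining $\theta$ mod $2$. By the holomorphic Lefschetz formula, the trace of $-1$ on the space of sections is $\frac18\sum_x(-1)^{Q(x)}$. This vanishes unless $Q$ is zero on the radical of $\theta$ mod $2$. In that case it is $\pm2$ for type $(1,1,4)$ and $\pm4$ for type $(1,2,2)$. The value $-4$ occurs exactly when $Q$ induces the unique anisotropic form on the two-dimensional quotient by the radical.

For the last statement, the origin is a base point of the odd bundle, and the other bundles in its class are its translates. ∎

For the geometry of these base points see [Ce].

Let $G$ have type $(1,2,2)$, with odd bundle $L$. We call $G$ *regular* if the map $H^0(L)\to T_0^\vee G$, $s\mapsto ds(0)$, is surjective. Its kernel is then spanned by one section $s_G$. We let $F=F_G$ be the tensor of third derivatives of $s_G$ at $0$. It is defined up to a scalar.

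For $\tau$ in the Siegel space $\mathfrak H_3$, put $G_\tau=\mathbb C^3/(\tau\mathbb Z^3+\operatorname{diag}(1,2,2)\mathbb Z^3)$. A basis of sections of the odd bundle is
$$\sum_{n\in\mathbb Z^3+(1/2,\,j/2,\,k/2)}\exp(\pi i\,{}^tn\tau n+2\pi i\,{}^tnz+\pi i\,n_1),\qquad j,k\in\{0,1\}.$$
Let $\vartheta_w(z,\tau)$ be the combination with coefficients $w\in\mathbb C^4$. In this basis the projective action of $K$ does not depend on $\tau$. The heat equation says that the derivative in the direction of a symmetric matrix $\dot\tau$ is
$$\partial_{\dot\tau}\vartheta_w=\frac1{4\pi i}\sum_{j,k}\dot\tau_{jk}\frac{\partial^2\vartheta_w}{\partial z_j\partial z_k}. \tag{2.3}$$
If $G_\tau$ is regular and $s_{G_\tau}=\vartheta_w$, we put $g(\tau)=[w]\in\mathbb P^3$.

## 3. The deformation

Let $l,m$ be two of the classes $l_i$. In this section $X$ is a deformation of $M$ such that
$$\operatorname{Pic}X=\mathbb Zl\oplus\mathbb Zm,\qquad l+m\text{ lies in the positive cone}. \tag{3.1}$$
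Such an $X$ is projective. We use $q$ to view curve classes in $\operatorname{Pic}X\otimes\mathbb Q$. They have integral degree on $l$ and $m$, so they lie in $\mathbb Zl\oplus\mathbb Zm$.

**Proposition 3.1.** *After possibly exchanging $l$ and $m$, the class $l$ is nef and one of the following holds.*

1. *The class $m$ is nef.*
2. *The nef cone is spanned by $l$ and $l+m$. The class $l+m$ contracts a disjoint union of subvarieties $P_i\cong\mathbb P^3$, on which $l$ and $m$ restrict to $\mathcal O(1)$ and $\mathcal O(-1)$. The Mukai flop $X^+$ along all the $P_i$ is projective, with nef cone spanned by $l+m$ and $m$.*
3. *The nef cone is spanned by $l$ and $l+m$, and $l+m$ contracts a prime divisor $E$ of class $m-l$.*

*Proof.* Suppose that a boundary ray of the nef cone is not isotropic. By the cone and base point free theorems it defines an extremal birational contraction $\pi\colon X\to\bar X$. We show that the ray is spanned by $l+m$.

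Assume that $\pi$ is small. By (C), the components of $\operatorname{Sing}\bar X$ have dimension $0$ or $2$. Suppose that $y$ is a general point of a two-dimensional component. Choose local functions $u,v$ vanishing at $y$ with Poisson bracket $\{u,v\}(y)\ne0$. Near $\pi^{-1}(y)$, the equations $u=v=0$ define a smooth symplectic 4-fold with trivial normal bundle, to which (D) applies. If instead $\operatorname{Sing}\bar X$ is finite, (D) applies to $\pi$ itself.

In either case we get $\mathbb P^k\subset X$, with $k=2$ or $k=3$ respectively, and $c(T_X)|_{\mathbb P^k}=(1-h^2)^{k+1}$. Let $C$ be the class of a line. As in [HHT], we restrict the formula for $c_2$. Since $q^\vee$ restricts to $q(C)h^2$, (2.1) gives
$$q(C)=-\frac{k+1}{2}.$$
The left side is an even integer. So $k=3$ and $C=\pm(m-l)$.

Assume that $\pi$ contracts a divisor $E$. By (C), $\pi(E)$ has dimension $4$, and transversally to its general point $\pi$ is the minimal resolution of a Du Val singularity. An end component $C$ of the exceptional curve has $(E,C)\in\{-1,-2\}$. Both $E$ and $C$ are orthogonal to our ray. Hence they are multiples of one primitive vector in the even lattice $\mathbb Zl\oplus\mathbb Zm$. This forces $E=C=\pm(m-l)$.

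Thus the only possible non-isotropic boundary ray is spanned by $l+m$. At least one boundary ray is therefore isotropic, and we name its generator $l$. Nefness of $l$ fixes the signs above. In the small case $m$ is relatively ample on $X^+\to\bar X$, so $X^+$ is projective. The same argument on $X^+$ determines its nef cone. ∎

Let $f\colon X\to B=\mathbb P^3$ be the fibration defined by $l$, and let $\Delta\subset B$ be its discriminant. Since $\int l^3m^3=24$, the restriction of $m$ to a smooth fibre is ample with $h^0=4$. The groups $K$ form a local system on $B\setminus\Delta$.

**Lemma 3.2.**

1. *The pull-back of a prime divisor of $B$ is reduced and irreducible.*
2. *If $K$ has trivial monodromy, then translation identifies $K$ with the kernel of $\operatorname{Aut}_0(X)\to PGL(H^0(l))$.*

*Proof.* (1) A prime divisor of $X$ which does not dominate $B$ is trivial on the general fibre. Its class is therefore a multiple of $l$. Since $f_*\mathcal O_X=\mathcal O_B$, it is the pull-back of a divisor of $B$. The assertion follows.

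(2) Translation by an element of $K$ is a birational automorphism. It preserves $\sigma$, because it acts trivially on the base and on vertical translation fields. Hence it acts trivially on the transcendental lattice. It fixes $l$, and therefore also $m$. So it fixes an ample class, is biregular, and lies in $\operatorname{Aut}_0(X)$.

Conversely, an element of the kernel preserves $\sigma$ and every fibre. It therefore acts on smooth fibres by translations, and these preserve $m$. ∎

### 3.1. Item (3) of Proposition 3.1 does not occur

Assume that it does. The divisor $E$ is $f$-ample. So, with $\mathcal E=f_*\mathcal O_X(E)$, we have $H^p(X,E+kl)=H^p(B,\mathcal E(k))$ for all $p$ and $k$.

The class $E-l=m-2l$ pairs negatively with the ample class $3l+2m$. By (B), $\mathcal E(-1)$ has no cohomology in degrees below $3$. Its Euler characteristic vanishes by (2.1), so $H^3(\mathcal E(-1))=0$. Multiplication by a linear form maps this group onto $H^3(\mathcal E)$, which therefore vanishes too. Using (2.1) again,
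$$0=\chi(E)=h^0(E)-h^1(E)+h^2(E).$$
Thus $H^1(X,E)\ne0$. We now show that this group is zero.

Let $Y=\pi(E)$, with its reduced structure. The higher direct images of $\mathcal O_X$ and $\mathcal O_X(-E)$ under $\pi$ vanish. Hence $R\pi_*\mathcal O_E=\mathcal O_Y$.

By (C), the irreducible 4-fold $Y$ is smooth and symplectic outside a subset of dimension at most $2$. Normalization therefore does not change $H^4(\mathcal O_Y)$, and the normalization has trivial dualizing sheaf. Consequently $h^4(\mathcal O_E)=1$.

The map $H^4(\mathcal O_X)\to H^4(\mathcal O_E)$ is nonzero, since $\sigma^2$, and hence the class of $\bar\sigma^2$, is nonzero on a resolution of $E$. So it is surjective. As $H^5(\mathcal O_X)=0$, we get $H^5(X,-E)=0$. Serre duality gives $H^1(X,E)=0$, a contradiction.

### 3.2. Item (1) of Proposition 3.1 does not occur for all pairs

For the known deformation classes, the relation between $K$ and $\operatorname{Aut}_0(X)$ was studied in [Ki]. Here we obtain it from base point freeness.

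**Lemma 3.3.** *Assume Item (1). The kernel of $\operatorname{Aut}_0(X)\to PGL(H^0(l))$ is isomorphic to $(\mathbb Z/4)^2$. It embeds in $PGL(H^0(m))$ as a subgroup equal to its own centralizer.*

*Proof.* By (A), $|m|$ is base point free, and it maps every smooth fibre of $f$ finitely onto $\mathbb P^3$. So $H^0(X,m)$ restricts isomorphically to each smooth fibre. By Lemma 2.2 the type is $(1,1,4)$. In view of (2.2) and Lemma 3.2, it suffices to show that the monodromy $T$ around a general point $b$ of any component of $\Delta$ is trivial on $K$.

The fibre $X_b$ is reduced by Lemma 3.2. We use its description by Hwang and Oguiso [HO]. A summary, including the polarization degrees computed below, is in [FWZ2, §2.3].

The singular locus of $X_b$ is a union of abelian surfaces, which are orbits of the Hamiltonian action of $T_b^\vee B$. The fibre is swept out by its characteristic curves, and there are two cases.

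* They are cycles or infinite chains of rational curves, and $T-1$ has rank $1$.
* They are Kodaira curves of type II, III or IV, $T$ has finite order, and $T-1$ has rank $2$.

Let $O$ be one of the abelian surfaces. The bundle $m|_O$ is ample and globally generated, so
$$\chi(m|_O)\ge3. \tag{3.2}$$
Let $\Gamma$ be the homology lattice of a nearby fibre. The Hamiltonian flows of the invariant periods give an action of the compact torus $(\Gamma^T\otimes\mathbb R)/\Gamma^T$ on a neighbourhood of $X_b$. All its orbit maps are homotopic. So an orbit in $O$ gives a map $\Gamma^T\to H_1(O;\mathbb Z)$ which pulls $c_1(m)$ back to $\theta$.

In the first case let $v$ be a primitive vector on the line $(T-1)\Gamma_{\mathbb Q}$, and write $\theta(v,\Gamma)=d\mathbb Z$ with $d>0$. Then $\Gamma^T=v^\perp$, and the form on $v^\perp/\mathbb Zv$ has Pfaffian $4/d$. Hence $\chi(m|_O)\le4/d$, and (3.2) gives $d=1$.

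In the second case put $\Gamma_1=(\Gamma^T)^\perp$ and $i=[\Gamma:\Gamma^T\oplus\Gamma_1]$. Sending each characteristic curve to its singular point gives a fibre bundle $X_b\to O$ with simply connected fibres. Specialization $\Gamma\to H_1(X_b;\mathbb Z)$ is onto, because $f$ has a local section. It follows that $H_1(O;\mathbb Z)=\Gamma/\Gamma_1$, and so
$$\chi(m|_O)=\frac{\operatorname{Pf}(\theta|_{\Gamma^T})}{i}=\frac4{\operatorname{Pf}(\theta|_{\Gamma_1})}.$$
By (3.2), $\Gamma_1$ is unimodular.

In both cases $(T-1)\Gamma$ lies in a unimodular sublattice of rank $2$, and $T$ is the identity on its orthogonal complement. So $T$ is trivial on $K=\Gamma^\vee/\Gamma$. ∎

**Proposition 3.4.** *After possibly changing the signs of all the $l_i$, there are a pair $l,m$ and a deformation $X$ satisfying (3.1) with the following property. Item (2) of Proposition 3.1 holds for $X$, and for every small deformation of $(X,l,m)$ of Picard number $2$.*

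*Proof.* The orthogonal complement of the $l_i$ is a positive definite plane. So there is a deformation $X_0$ on which all the $l_i$ have type $(1,1)$. We may assume that they lie in the closure of the positive cone.

Let $D$ be a small Kuranishi space of $X_0$, and let $D_i\subset D$ be the smooth connected hypersurface where $l_i$ has type $(1,1)$. A very general point of $D_i\cap D_j$ satisfies (3.1). By (E), the group $\mathcal G=\operatorname{Aut}_0(X_0)$ acts on the family and equals $\operatorname{Aut}_0$ of every member.

Suppose that every $D_i\cap D_j$ contains a point satisfying (3.1) and Item (1). By (A), these points lie in the open subset of $D_i$ where $l_i$ has no higher cohomology. This subset is connected, and over it $\mathcal G$ acts on a bundle of projective spaces $\mathbb P(H^0(l_i))$. Since $\mathcal G$ is finite, the kernel $K_i$ of the action on a fibre is constant.

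By Lemma 3.3, the $K_i$ are normal subgroups isomorphic to $(\mathbb Z/4)^2$, and $K_i\cap K_j=1$ for $i\ne j$. In particular they commute with one another.

Now work at the chosen point of $D_1\cap D_2$. The image of $K_i$ in $PGL(H^0(l_2))$ centralizes that of $K_1$, so it is contained in it. Therefore
$$K_i\subset K_1K_2\cong(\mathbb Z/4)^4\qquad(1\le i\le6).$$
The six subgroups contain $18$ distinct involutions. But $(\mathbb Z/4)^4$ has only $15$.

Hence for some pair, every point of $D_i\cap D_j$ with Picard number $2$ satisfies Item (2). Choose such a point and name the pair so that $l$ is nef. Ampleness of $2l+m$ is an open condition, so the same naming works nearby. ∎

## 4. The linear system $|m|$

We now assume (3.1) and Item (2) of Proposition 3.1. Each $P_i$ is a section of $f$, because $l|_{P_i}=\mathcal O(1)$. We take one of them, $P$, as zero section. Put $H=H^0(X,m)$. By (A) on $X^+$, this space has dimension $4$.

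**Lemma 4.1.** *The evaluation map $H\otimes\mathcal O_B\to f_*m$ is an isomorphism.*

*Proof.* Put $\mathcal E=f_*m$. As before, $H^p(\mathcal E(k))=H^p(X,m+kl)$.

The flopping loci have codimension $3$, so $H^1(X,m-l)=H^1(X^+,m-l)$. This vanishes by (B), since $m-l$ pairs negatively with the ample class $l+2m$ of $X^+$.

On $X$, both $m-2l$ and $m-3l$ pair negatively with $3l+2m$. Also $\chi(m-3l)=0$. So (B) gives $H^2(\mathcal E(-2))=H^3(\mathcal E(-3))=0$.

Thus $\mathcal E$ is $0$-regular and hence globally generated. It has rank $4$ and four independent sections, so it is free. ∎

**Lemma 4.2.** *Each smooth fibre $X_b$ is a regular abelian 3-fold of type $(1,2,2)$, and $m|_{X_b}$ is its odd bundle. The local system $K$ is constant.*

*Proof.* On the blow-up of $\bigcup P_i$, the pull-back of $m$ minus the exceptional divisor equals the pull-back of $m$ from $X^+$. This bundle is base point free. So the base locus of $|m|$ is $\bigcup P_i$, and differentiation along $P$ gives a surjection
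$$H\otimes\mathcal O_P\longrightarrow N_P^\vee\otimes m\cong T_B(-1), \tag{4.1}$$
where the isomorphism is given by $\sigma$. All four sections of $T_B(-1)$ are needed to generate it. Hence $H\cong H^0(T_B(-1))$. This identifies $B$ with the space $\mathbb P(H)$ of lines in $H$, and (4.1) with the Euler map.

Fibrewise multiplication by $-1$ is a birational involution fixing $l$. It therefore fixes $m$ and is biregular. It acts by $-1$ on $N_P$. With the linearization which is trivial along $P$, it acts by $-1$ on $H$, because of (4.1). Lemmas 4.1 and 2.2 now show that $m|_{X_b}$ is odd of type $(1,2,2)$. Regularity is the surjectivity of (4.1).

The base locus of $m|_{X_b}$ is invariant under $K$ and contains $0$. So every element of $K$ lies on one of the disjoint sections $P_i$, and $K$ has no monodromy. ∎

For manifolds already known to be deformations of OG6, this polarization type was found in [MR].

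Let $V\subset B\setminus\Delta$ be a small ball. A symplectic basis of the homology of the fibres gives a period map $\tau\colon V\to\mathfrak H_3$ and isomorphisms $X_b\cong G_{\tau(b)}$. The form $\sigma$ identifies $T_bB$ with $T_0^\vee X_b=(\mathbb C^3)^\vee$. By Donagi and Markman [DM] there is then a symmetric tensor $c\in S^3\mathbb C^3$ such that
$$d\tau(\xi)=c(\xi,\cdot,\cdot).$$

**Proposition 4.3.** *The map $g\circ\tau$ is the restriction of a projective isomorphism $\alpha\colon B\to\mathbb P^3$. At every point of $V$,*
$$c\cdot F\in\mathbb C^*\cdot\operatorname{Id}. \tag{4.2}$$

*Proof.* Restriction to $X_b$ and the theta basis give isomorphisms $\alpha_b\colon\mathbb P(H)\to\mathbb P^3$. By Lemmas 4.2 and 3.2, $K$ acts on $X$ and hence on $\mathbb P(H)$. Each $\alpha_b$ intertwines this fixed action with the fixed action on $\mathbb P^3$. By (2.2) there are only finitely many such maps, so $\alpha_b=\alpha$ is constant. The kernel of the Euler map at $b$ is the line $b$. Thus $g(\tau(b))=\alpha(b)$.

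Let $w(b)\in\mathbb C^4$ be a local lift of $\alpha(b)$. Since (4.1) is the Euler map, there is a nowhere vanishing function $\lambda$ such that
$$d_z\vartheta_{\partial_\xi w}(0,\tau(b))=\lambda(b)\,\xi\qquad(\xi\in T_bB). \tag{4.3}$$
Differentiate the identity $d_z\vartheta_{w(b)}(0,\tau(b))=0$ in the direction $\xi$. By (2.3) and (4.3),
$$\lambda\,\xi_r+\frac1{4\pi i}\sum_{a,j,k}\xi_a\,c^{ajk}F_{jkr}=0.$$
This holds for all $\xi$, which proves (4.2). ∎

## 5. The cubic $F$

To use (4.2) we need the following result.

**Proposition 5.1.** *The cubic $F$ of the general fibre of $f$ is smooth.*

### 5.1. Principally polarized double covers

Let $G$ have type $(1,2,2)$. There are three sublattices $\Gamma_0\subset\Gamma$ of index $2$ containing $2\Gamma^\vee$. On each, $\theta/2$ is unimodular. They give three double covers $\pi\colon J\to G$ with $J$ principally polarized, which we call the *covers* of $G$. Let $\eta$ generate $\ker\pi$.

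The quadratic form in Lemma 2.2 restricts on $\Gamma_0$ to the Weil pairing with $\eta$. Hence, for any symmetric theta divisor $\Theta$,
$$\pi^*L\cong\mathcal O_J(\Theta+t_\eta^*\Theta).$$
The trace formula shows that the odd sections of this bundle form a space of dimension $4$. This space is therefore $\pi^*H^0(L)$.

Let $\mathcal R$ be the moduli space of pairs $(J,\eta)$, and let $\mathcal A$ be that of abelian 3-folds of type $(1,2,2)$. Both are irreducible of dimension $6$, and $\mathcal R\to\mathcal A$ is finite. The pairs with $J$ a polarized product form a locus of dimension $4$. For all other pairs, $J$ is the Jacobian of a smooth curve $D$ of genus $3$.

We call $(J,\eta)$ *special* if some even symmetric theta divisor $\Theta$ passes through $0$ while $t_\eta^*\Theta$ is odd. This is a closed condition. For a Jacobian it means that $D$ is hyperelliptic and $\eta=w_1-w_2$ is a difference of Weierstrass points. If $G$ is regular and its cover is special, then
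$$\pi^*\operatorname{div}(s_G)=\Theta+t_\eta^*\Theta. \tag{5.1}$$
In this case $F$ is the product of a quadratic and a linear form, so it is singular.

For $D$ non-hyperelliptic we recall a classical construction [Do, §6.2]. Let $u,v$ be a basis of $H^0(K_D+\eta)$. Let $Q_1,Q_2,Q_3$ be the conics in the canonical plane which restrict to $u^2,uv,v^2$. Then $D$ has equation $Q_1Q_3=Q_2^2$. The net spanned by the $Q_i$ has no base point, since $D$ is smooth.

**Lemma 5.2.** *Suppose that $J$ is the Jacobian of $D$. Then $G$ is regular. If $(J,\eta)$ is not special, then $F\ne0$. If $D$ is not hyperelliptic, then $F$ is the Jacobian determinant of the net, and it is smooth unless the net contains a double line.*

*Proof.* Suppose first that $\eta=w_1-w_2$. For $3\le i<j\le8$, the theta characteristic $\kappa=w_i+w_j$ is odd, while $\kappa+\eta$ is even and not effective. The product of their theta functions is an odd section. Its differential at $0$ defines the chord through the images of $w_i$ and $w_j$ on the canonical conic. These chords span the space of linear forms, so $G$ is regular.

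Now suppose that $(J,\eta)$ is not special. No nonzero odd section vanishes on the surface $D-D$. Indeed, for $D$ non-hyperelliptic this surface has class $2\Theta$, so it would be the whole divisor of the section. But it has even multiplicity $4$ at the origin. For $D$ hyperelliptic it is the even theta divisor through $0$, and an odd section containing it would make the pair special.

Let $\delta\colon D\times D\to J$ be the difference map and $\Delta_D$ the diagonal. Then
$$\delta^*\pi^*L=\big((K_D+\eta)\boxtimes(K_D+\eta)\big)(2\Delta_D).$$
An odd section with zero differential at $0$ vanishes to order at least $3$ along $\Delta_D$. Its pull-back therefore lies in
$$H^0\Big(\big((K_D+\eta)\boxtimes(K_D+\eta)\big)(-\Delta_D)\Big)=\mathbb C\,(u\otimes v-v\otimes u).$$
So $G$ is regular. Comparing leading terms along the diagonal, we see that $F$ pulls back under the canonical map to a nonzero multiple of the Wronskian of $u,v$.

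Let $D$ be non-hyperelliptic. The net defines a finite map $\mathbb P^2\to\mathbb P^2$ under which $D$ is the preimage of a conic. By adjunction, the Jacobian determinant cuts on $D$ the ramification divisor of $(u:v)$. So does $F$. A cubic is determined by its restriction to $D$, so the two cubics are proportional.

Finally let $x$ be a singular point of the Jacobian cubic, and consider the matrix $(\partial_jQ_i(x))$. If it has corank at least $2$, a pencil of conics is singular at $x$, and this pencil contains a double line. If it has corank $1$, let $y$ span its kernel and let $Q$ be the conic singular at $x$. Vanishing of the differential of the determinant says that $Q$ is singular at $y$. Also $y\ne x$, since $x$ is not a base point. So $Q$ is a double line. ∎

**Lemma 5.3.** *Let $G$ be regular.*

1. *If a special cover of $G$ is a Jacobian, no other cover of $G$ is special.*
2. *If $F_G$ is singular, at least one cover of $G$ is special.*

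*Proof.* (1) By (5.1), the surface $S=\operatorname{div}(s_G)$ is reduced and irreducible, and $\Theta\to S$ is its normalization. By the Lefschetz theorem, the image of $H_1(\Theta;\mathbb Z)$ in $\Gamma$ is $\Gamma_0$.

For any other special cover, the pull-back of $S$ is reduced with at most two components. So its theta divisor is also irreducible and normalizes $S$. The two sublattices therefore coincide.

(2) Let $Z\subset\mathcal A$ be the locus of regular $G$ with $F$ singular. A general net contains no double line, so $Z$ is a proper subset of the regular locus. It is locally defined by the discriminant of $F$, and hence has pure dimension $5$. Consider three loci of Jacobians in $\mathcal R$:

* $\mathcal R_s$, the special pairs;
* $\mathcal R_h$, the non-special hyperelliptic pairs;
* $\mathcal R_d$, the non-hyperelliptic pairs whose net contains a double line.

The first two are irreducible of dimension $5$. They correspond to splitting eight branch points as $2+6$ and $4+4$. The third has dimension at most $5$. It is irreducible, because the triples of conics whose span contains a square form an irreducible variety.

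We claim that $F$ is smooth at a general point of $\mathcal R_h$. Take general conics $Q,Q',Q''$ and consider the family of smooth curves
$$D_t=\{Q=ty,\ \ y^2=Q'Q''\}\subset\mathbb P(1,1,1,2)$$
for small $t$. Let $\eta_t$ be the class of $\{Q'=y=0\}$ minus the canonical class. Then $(D_0,\eta_0)$ belongs to $\mathcal R_h$. For $t\ne0$ the net is $\langle Q,Q',Q''\rangle$, so $[F]$ is a fixed smooth cubic. By Lemma 5.2, $[F]$ is defined and continuous at $t=0$ as well. The claim follows.

Now take a general point of $\mathcal R_s$. Let $G\in Z$ be its image, and let $(J,\eta)$ be another cover of $G$. For dimension reasons $J$ is not a product. By the claim and the same dimension count, $(J,\eta)\notin\mathcal R_h$. It is not special, by (1). So it lies in $\mathcal R_d$, by Lemma 5.2.

These points form a five-dimensional family and are therefore dense in $\mathcal R_d$. Hence the image of $\mathcal R_d$ in $\mathcal A$ lies in the closure of the image of $\mathcal R_s$.

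A general point of any component of $Z$ has its covers in $\mathcal R_s\cup\mathcal R_d$. Thus $Z$ lies in the closure of the image of $\mathcal R_s$. Having a special cover is a closed condition, and (2) follows. ∎

### 5.2. Proof of Proposition 5.1

The covers of the smooth fibres form an étale triple cover $\widetilde B\to B\setminus\Delta$. We first show that it is connected.

Otherwise it has a section. This gives a connected étale double cover of $f^{-1}(B\setminus\Delta)$ which splits over the zero section. By Lemma 3.2, the divisor over each component of $\Delta$ is prime, and $P$ meets it transversally at a smooth point. So a meridian of this divisor can be chosen in $P$. The double cover therefore extends to an étale cover of $X$. This is impossible, as $X$ is simply connected.

Suppose that $F$ is singular for all smooth fibres. By Lemma 5.3(2), the closed locus of special covers in $\widetilde B$ surjects onto $B\setminus\Delta$. So it is all of $\widetilde B$. By Lemma 5.3(1), all the covers are products.

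Over a small ball, one of them is then the product of a family of elliptic curves and a family of abelian surfaces. Use a coordinate $z_1$ on the first factor and $z_2,z_3$ on the second. The derivative of the period map is block diagonal. Since $c$ is symmetric, $c^{1jk}=0$ unless $j=k=1$.

By (5.1), the pull-back of $s_G$ has the form $\varphi(z_1)\psi(z_2,z_3)$, where $\varphi$ vanishes to order $e\le2$ at $0$. Hence $F=z_1^eF'(z_2,z_3)$.

If $e\le1$, then $F_{11r}=0$ for all $r$, and the first row of $c\cdot F$ is zero. If $e=2$, then $F$ depends on only two linear forms, and again $c\cdot F$ is not invertible. Both cases contradict (4.2). ∎

## 6. Proof of Theorem 1.2

Define
$$\mathcal W=\{(\tau,[c])\in\mathfrak H_3\times\mathbb P(S^3\mathbb C^3)\ :\ G_\tau\text{ is regular},\ F\text{ is smooth},\ c\cdot F\in\mathbb C^*\operatorname{Id}\}.$$
The equation $c\cdot F=0$ says that $c$, as a functional on cubic forms, annihilates the Jacobian ideal of $F$. If $F$ is smooth, that ideal has codimension $1$ in degree $3$. So the map
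$$S^3\mathbb C^3\longrightarrow\operatorname{End}\mathbb C^3,\qquad c\longmapsto c\cdot F,$$
has a one-dimensional kernel $\mathbb Cc_0$ and is surjective. Therefore $\mathcal W$ is a bundle of affine lines over a dense open subset of $\mathfrak H_3$.

The tensor $c_0$ is not a cube, since $p^3\cdot F=0$ would make $p$ a singular point of $F$.

By Propositions 4.3 and 5.1, a manifold $X$ as in Section 4, a general point $b\in B$ and a symplectic basis of $H_1(X_b;\mathbb Z)$ define a point of $\mathcal W$.

### 6.1. One point determines the fibration

**Proposition 6.1.** *Let $X$ and $X'$ be as in Section 4, possibly for different manifolds $M$. If they define the same point of $\mathcal W$, then they are birational.*

*Proof.* Identify both bases with $\mathbb P^3$ by Proposition 4.3. Both period maps are then local sections of $g$.

Near the given point of $\mathfrak H_3$, choose a holomorphic lift $w(\tau)$ of $g(\tau)$. This fixes the scale of $F$. It also gives an isomorphism
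$$\gamma_\tau\colon T_{g(\tau)}\mathbb P^3=\mathbb C^4/\mathbb Cw(\tau)\longrightarrow(\mathbb C^3)^\vee,\qquad \dot w\longmapsto d_z\vartheta_{\dot w}(0,\tau).$$
Choose $c_0(\tau)$ and $c_1(\tau)$ holomorphically, with $c_1\cdot F=-4\pi i\operatorname{Id}$. The computation in Proposition 4.3 shows that each period map satisfies
$$d\tau(\xi)=(c_1+sc_0)(\gamma_\tau\xi,\cdot,\cdot)$$
for some holomorphic function $s$. In local coordinates on $\mathbb P^3$ this reads
$$\partial_i\tau=\Phi_i(\tau)+s\Psi_i(\tau),\qquad i=1,2,3. \tag{6.1}$$
The functions $\Phi_i,\Psi_i$ do not depend on the fibration. Since $c_0$ is not a cube, the $\Psi_i$ span a space of dimension at least $2$.

Equality of mixed derivatives in (6.1) gives
$$(\partial_js)\Psi_i-(\partial_is)\Psi_j=R_{ij}(\tau,s),$$
where the holomorphic functions $R_{ij}$ are again independent of the fibration. The linear map $(a_i)\mapsto(a_j\Psi_i-a_i\Psi_j)_{i,j}$ is injective. Applying a holomorphic left inverse, we get equations $\partial_is=R_i(\tau,s)$.

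Together with (6.1), these express all first derivatives of $(\tau,s)$ in terms of $(\tau,s)$. Our two solutions have the same initial value. So they agree on a ball $V$, and we obtain an isomorphism $\psi$ of the two polarized families over $V$.

It remains to make $\psi$ algebraic. The symplectic forms identify both relative Lie algebras with $T^\vee B$. By (4.3), both identifications are proportional to the one defined by $\gamma_\tau$. So the differential of $\psi$ is multiplication by a function $u$ on $V$.

The period lattices in $T^\vee V$ consist of closed 1-forms, and $\psi$ matches them. Thus $du\wedge\beta=0$ for every period $\beta$. The periods span the cotangent spaces, so $u$ is constant.

Let $B^\circ$ be the Zariski open set over which both fibrations are smooth. The scheme of isomorphisms of the two polarized abelian schemes is finite over $B^\circ$. Consider the reduced closed subscheme of isomorphisms with differential $u\cdot\operatorname{Id}$. It has at most one point in each fibre, and its image contains $V$. So it maps isomorphically onto $B^\circ$. The resulting section is a birational map $X\dashrightarrow X'$. ∎

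### 6.2. End of the proof

Let $\overline{\mathcal W}$ be the quotient of $\mathcal W$ by a torsion-free congruence subgroup. The odd bundle and the cubic $[F]$ are defined algebraically over the corresponding fine moduli space. So $\overline{\mathcal W}$ is an irreducible algebraic variety of dimension $7$.

Take $X$ from Proposition 3.4. The deformation space of $(X,l,m)$ has dimension $b_2-4=4$. Using the Hilbert scheme for a multiple of $2l+m$ and the relative Picard scheme, we place $(X,l,m)$ in an algebraic family over a smooth irreducible 4-fold $S$ whose period map is a local isomorphism.

By Proposition 3.4, Item (2) holds on a Zariski dense subset of $S$. After shrinking $S$ and taking a finite étale cover, the fibration and its section $P$ are therefore defined over $S$. Section 4 then applies to every member of Picard number $2$.

Add a level structure on the smooth fibres. We obtain an irreducible 7-fold $\mathcal B$, étale over an open subset of $S\times\mathbb P^3$. The class $[c]$ is algebraic, being defined by $\sigma$ and the Kodaira–Spencer map. So, after shrinking $\mathcal B$, Propositions 4.3 and 5.1 give a morphism
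$$\mu_M\colon\mathcal B\longrightarrow\overline{\mathcal W}.$$

We claim that $\mu_M$ is generically finite. Otherwise a curve in a fibre passes through a very general point. All but countably many points of this curve lie over members of Picard number $2$. By Proposition 6.1, these members are birational to one another.

Birational maps induce Hodge isometries of $H^2$, so only countably many points of $S$ occur. The curve therefore lies over a single point of $S$. This is impossible, because the period map of a fixed fibration is an immersion by Proposition 4.3.

Since both varieties have dimension $7$, the map $\mu_M$ is dominant. By Subsection 2.2, the whole argument also applies with OG6 in place of $M$. A very general point of $\overline{\mathcal W}$ is thus defined both by a deformation of $M$ and by a deformation of OG6, each of Picard number $2$. These two manifolds are birational by Proposition 6.1, and hence deformation equivalent by [Hu]. This proves Theorems 1.2 and 1.1. ∎

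### 6.3. Comments

The proof describes the general Lagrangian fibration with a section of the kind found in Section 4 as a solution of the explicit system (6.1). The system is completely integrable, since its solutions pass through a dense subset of $\mathcal W$. A general abelian 3-fold of type $(1,2,2)$ is a fibre of a one-parameter family of these fibrations.

In dimension 4, two isotropic classes suffice to recognize the Hilbert scheme type [DHMV]. Two of the classes in (1.1) would not suffice here, since the generalized Kummer 6-fold also has Fujiki constant $60$ and its lattice contains a hyperbolic plane. We do not obtain a classification of all irreducible symplectic 6-folds: the value of the Fujiki constant is used from Proposition 2.1 onwards.

## References

[BS] T. Beckmann, J. Song, *Second Chern class and Fujiki constants of hyperkähler manifolds*, arXiv:2201.07767.

[Ce] L. Cesarano, *Very ampleness of the canonical bundle of surfaces of type (1,2,2) on abelian threefolds*, arXiv:1808.05302.

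[CMS] K. Cho, Y. Miyaoka, N. Shepherd-Barron, *Characterizations of projective space and applications to complex symplectic manifolds*, Adv. Stud. Pure Math. 35 (2002).

[DHMV] O. Debarre, D. Huybrechts, E. Macrì, C. Voisin, *Computing Riemann–Roch polynomials and classifying hyper-Kähler fourfolds*, J. Amer. Math. Soc. 37 (2024).

[Do] I. Dolgachev, *Classical Algebraic Geometry: A Modern View*, Cambridge University Press, 2012.

[DM] R. Donagi, E. Markman, *Cubics, integrable systems, and Calabi–Yau threefolds*, Israel Math. Conf. Proc. 9 (1996).

[EM] P. Engel, M. Mauri, *Hyperkähler SYZ conjecture*, arXiv:2610.12277.

[FWWZ] J. Fu, B. Wang, S. Wang, Z. Zheng, *A sharp bound for the second Betti number of hyperkähler sixfolds*, arXiv:2610.15803.

[FWZ1] J. Fu, S. Wang, Z. Zheng, *Hyperkähler fourfolds with $b_2=23$ are of $K3^{[2]}$ type*, arXiv:2612.04197.

[FWZ2] J. Fu, S. Wang, Z. Zheng, *Hyperkähler sixfolds with $b_2=23$ are of $K3^{[3]}$ type*, arXiv:2612.20921.

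[HHT] D. Harvey, B. Hassett, Y. Tschinkel, *Characterizing projective spaces on deformations of Hilbert schemes of K3 surfaces*, Comm. Pure Appl. Math. 65 (2012).

[HT] B. Hassett, Y. Tschinkel, *Hodge theory and Lagrangian planes on generalized Kummer fourfolds*, Mosc. Math. J. 13 (2013).

[Hu] D. Huybrechts, *Compact hyperkähler manifolds: basic results*, Invent. Math. 135 (1999); erratum, 152 (2003).

[HO] J.-M. Hwang, K. Oguiso, *Characteristic foliation on the discriminant hypersurface of a holomorphic Lagrangian fibration*, Amer. J. Math. 131 (2009).

[Ka] D. Kaledin, *Symplectic singularities from the Poisson point of view*, J. Reine Angew. Math. 600 (2006).

[KV] L. Kamenova, M. Verbitsky, *Lagrangian fibrations on hyperkähler manifolds have no multiple fibers in codimension one*, arXiv:2609.14804.

[Ki] Y.-J. Kim, *The dual Lagrangian fibration of known hyper-Kähler manifolds*, arXiv:2109.03987.

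[KOS] Y.-J. Kim, K. Oguiso, E. Shinder, *Obstructions for codimension one multiple fibers of Lagrangian and Calabi–Yau fibrations*, arXiv:2608.10102.

[LL] D. Li, Y. Li, *Isolated symplectic singularities admitting symplectic resolutions*, arXiv:2611.04630.

[Li] Z. Liu, *Smoothness criterion for Fano orbifolds and bases of Lagrangian fibrations*, arXiv:2610.20496.

[Ma] D. Matsushita, *Higher direct images of dualizing sheaves of Lagrangian fibrations*, Amer. J. Math. 127 (2005).

[MR] G. Mongardi, A. Rapagnetta, *Monodromy and birational geometry of O'Grady's sixfolds*, J. Math. Pures Appl. 146 (2021).

[OG1] K. O'Grady, *A new six-dimensional irreducible symplectic variety*, J. Algebraic Geom. 12 (2003).

[OG2] K. O'Grady, *Irreducible symplectic 4-folds numerically equivalent to $(K3)^{[2]}$*, Commun. Contemp. Math. 10 (2008).

[OA1] OpenAI, *The strong hyperkähler SYZ conjecture*, preprint (2026), github.com/openai/math.

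[OA2] OpenAI, *Projective-space bases of Lagrangian fibrations*, preprint (2026), github.com/openai/math.

[Ra] A. Rapagnetta, *Topological invariants of O'Grady's six dimensional irreducible symplectic variety*, Math. Z. 256 (2007).

[Ve] M. Verbitsky, *Quaternionic Dolbeault complex and vanishing theorems on hyperkähler manifolds*, Compos. Math. 143 (2007).

[WW] J. Wierzba, J. Wiśniewski, *Small contractions of symplectic 4-folds*, Duke Math. J. 120 (2003).
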